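\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\dv}{\mathop{\rm div}\nolimits}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}

\begin{document}

\begin{center}
{\LARGE\bf Lower bounds on the energy of\\[2mm] asymptotically locally AdS$_4$ spacetimes}\\[5mm]
Claude. Autonomous unpublished manuscript
\end{center}

\begin{center}{\bf ABSTRACT}\end{center}
We show that the holographic energy of four dimensional asymptotically locally AdS spacetimes is bounded from below for every static conformal boundary with compact sections. We assume a maximal initial value surface with non-negative matter density, but no condition on spinors. The bound depends only on the area, curvature and injectivity radius of the section, and it holds for any genus and any bulk topology. It follows from a local inequality for the energy density smeared over a disc. For higher genus sections of non-positive curvature onto which the bulk retracts, we obtain a bound with the optimal constant, which is set by the extremal hyperbolic black hole.

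\tableofcontents

\section{Introduction}

In the AdS/CFT correspondence the metric on the conformal boundary may be chosen freely, and each choice defines a class of asymptotically locally AdS (AlAdS) spacetimes. When the boundary is static, the holographic stress energy tensor \cite{BK,dHSS} assigns a conserved energy $E_h$ to every member of the class. The dual field theory can have a ground state only if $E_h$ is bounded from below. One would therefore like to know for which boundary metrics such a bound exists.

Cheng and Skenderis \cite{CS} studied this question with the spinorial method of \cite{Witten,GHW}. In four dimensions they obtained $E_h\geq 0$, provided the boundary admits a spinor that satisfies a differential condition, squares to the timelike Killing vector, and extends to a regular Witten spinor. These requirements are restrictive. Related spinorial theorems \cite{Wang,CH,CMT,Ral} concern sections with Killing or parallel spinors, which in this dimension are round or flat. Recently Chru\'sciel and Wutte \cite{CW} treated arbitrary metrics on the sphere, and on the torus with trivial spin structure. The positive quantity they find is the energy density weighted by the uniformizing conformal factor, which in general is not conserved. For $E_h$ itself they give a bound for vacuum solutions close to a static one near AdS.

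For a general boundary a lower bound on $E_h$ has to be negative. Static vacuum solutions without horizons have $E_h\leq0$ \cite{HW}, and the AdS soliton \cite{HM} and some hyperbolic black holes have $E_h<0$. Negative bounds are known in two cases, both for sections of constant curvature and for initial data with scalar curvature $R\geq-6$. For flat tori, Brendle and Hung \cite{BH} proved the conjecture of Horowitz and Myers. For hyperbolic sections and a horizon of the same genus, Lee and Neves \cite{LN} showed that the {\it supremum} of the energy density exceeds that of the extremal black hole. The corresponding statement for the total energy would follow from a Penrose inequality conjectured in \cite{ChS}, but it does not follow from \cite{LN}.

In this paper we prove that in four dimensions $E_h$ is bounded from below for {\it all} static boundaries with compact sections. We also prove the sharp bound on the total energy in the hyperbolic case, and extend it to variable non-positive curvature. As in \cite{BH,LN} we use $R\geq-6$, which holds on a maximal slice when the matter density is non-negative. The spinorial theorems do not need a maximal slice, and in this respect they remain more general.

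Instead of a spinor we use the level surfaces of a function. This method is due to Stern \cite{Stern} and was applied to the ADM mass in \cite{BKKS}. In the hyperbolic setting it has been used with the equation $\Delta u=3|\nabla u|$ \cite{BHKKZ,AHK}. We add two ingredients. The first is a new equation, modelled on the extremal black hole, whose boundary term can be estimated without knowing the solution. The second is to apply the method to lapse functions supported in small discs. Such lapses do not feel the topology, and the energy is linear in the lapse, so the resulting inequalities can be added.

The plan of the paper is the following. Section 2 contains the definitions and assumptions. In section 3 we derive the bulk identity, and in section 4 we solve the equation on a regulated slice and obtain an inequality on the regulating surface. The regulator is removed in section 5, and the bounds on $E_h$ are stated in section 6. Section 7 is devoted to examples and section 8 to a discussion. The longer computations are given in the appendices.

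\section{AlAdS spacetimes and their energy}

We set $\Lambda=-3$ and $\kappa^2=8\pi G$. Near the conformal boundary the metric is \cite{FG,dHSS}
\begin{equation}\label{FG}
ds^2=\frac{1}{z^2}\left(dz^2+g_{ij}(x,z)dx^idx^j\right),\qquad
g=g_{(0)}+z^2g_{(2)}+z^3g_{(3)}+o(z^3),
\end{equation}
where $-g_{(2)}$ is the Schouten tensor of $g_{(0)}$ and $g_{(3)}$ is traceless. Matter is allowed if it decays fast enough for this to hold. All expansions are assumed to remain valid under differentiation along the boundary and under $z\partial_z$. The holographic stress energy tensor is
\begin{equation}
T_{ij}=\frac{3}{2\kappa^2}\,g_{(3)ij}.
\end{equation}
There is no conformal anomaly, so $T_{ij}\to e^{-\sigma}T_{ij}$ under $g_{(0)}\to e^{2\sigma}g_{(0)}$ \cite{dHSS}.

Let $\Sigma$ be a closed connected spacelike section of the boundary, with metric $h$, Gauss curvature $K$ and unit normal $e_0$. We assume that $\Sigma$ is umbilic, i.e.\ that its extrinsic curvature in $g_{(0)}$ is pure trace. To a lapse function $N$ on $\Sigma$ we associate the charge
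\begin{equation}\label{Q}
Q[N]=\frac{1}{\kappa^2}\int_\Sigma N\mu\,dA_h,\qquad \mu=\kappa^2\,T(e_0,e_0).
\end{equation}
It is Weyl invariant if $N\to e^\sigma N$. A conformally static boundary has a representative $g_{(0)}=-dt^2+h$. Its constant time sections are umbilic, and in this representative
\begin{equation}
E_h=Q[1].
\end{equation}
Where $N>0$ we also define
\begin{equation}
\cK[N]=-K-\Delta_h\ln N ,
\end{equation}
so that $N^{-2}h$ has Gauss curvature $-N^2\cK[N]$. Under Weyl transformations $\cK\to e^{-2\sigma}\cK$. Hence the sign of $\cK$ and the measure $N|\cK|^{3/2}dA_h$ are invariant.

We assume throughout that the spacetime contains a smooth, connected, orientable spacelike hypersurface $C$ with the following properties.
\begin{enumerate}
\item[(i)] $C$ ends on $\Sigma$. Near $\Sigma$ it is a graph $t=\tau_1z+\tau_2z^2+O(z^3)$ with $|\tau_1|<1$, where $t$ is the Gaussian time of $\Sigma$ in $g_{(0)}$.
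\item[(ii)] $C$ is maximal and the matter energy density on it is non-negative.
\item[(iii)] Removing the collar $z<\epsilon$ of $\Sigma$ leaves a compact manifold $C_\epsilon$. Its boundary consists of the regulating surface $\Sigma_\epsilon$ at $z=\epsilon$ and a possibly empty inner boundary, whose mean curvature is non-negative.
\end{enumerate}
The mean curvature $H$ of a boundary is the divergence of the normal $n$ that points out of the manifold. Thus (iii) allows minimal surfaces as inner boundaries. It also allows further AlAdS ends, which we cut off at large radius.

By (ii) and the Hamiltonian constraint, the scalar curvature of $C$ satisfies
\begin{equation}\label{R6}
R\geq-6 .
\end{equation}
In appendix \ref{appA} we show that for any metric $h$ in the conformal class of $\Sigma$ there is a representative $g_{(0)}$ for which the induced metric $\gamma$ and the mean curvature of $\Sigma_\epsilon$ obey
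\begin{equation}\label{exp}
\gamma=\epsilon^{-2}\left(h+O(\epsilon^2)\right),\qquad
\delta\equiv2-H=-\epsilon^2K+\epsilon^3\mu+o(\epsilon^3).
\end{equation}
In particular the Gauss curvature of $\gamma$ is $K_\gamma=\epsilon^2K+O(\epsilon^4)$. Only (iii), (\ref{R6}) and (\ref{exp}) are used below, so our results may also be read as statements about Riemannian three-manifolds.

\section{The bulk identity}

Let $u$ be a positive function on a three-manifold, and write $p=|\nabla u|$ and $\nu=\nabla u/p$. We denote by $H_L$, $K_L$ and $A^\circ$ the mean curvature, Gauss curvature and traceless extrinsic curvature of the level surfaces $L_c=\{u=c\}$, and by $\nabla_L$ the gradient along them. The Bochner formula and the Gauss equation give, where $p>0$ \cite{Stern},
\begin{equation}\label{stern}
\dv(\nabla p-\Delta u\,\nu)=\frac{|\nabla_Lp|^2}{p}+\frac p2|A^\circ|^2+\frac34pH_L^2-H_L\Delta u+p\left(\frac R2-K_L\right).
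\end{equation}
In the spirit of \cite{AMO} we add a term that depends on $u$ and $p$, and consider
\begin{equation}
W=\nabla p-\Delta u\,\nu+\Phi(u,p)\,\nu .
\end{equation}
Since $\partial_\nu p=\Delta u-pH_L$, the new term contributes
\begin{equation}\label{extra}
\dv(\Phi\nu)=\Phi H_L+p\Phi_u+\Phi_p(\Delta u-pH_L),
\end{equation}
where subscripts on $\Phi$ are partial derivatives. Suppose that $u$ satisfies
\begin{equation}\label{eq}
\Delta u=F(u,p)\equiv\Phi+\tfrac12p\Phi_p .
\end{equation}
Then the terms of (\ref{stern}) and (\ref{extra}) that contain $H_L$ or $\Phi$ add up to
\[
\tfrac34p(H_L-\Phi_p)^2+\Phi\Phi_p-\tfrac14p\Phi_p^2+p\Phi_u .
\]
We therefore require
\begin{equation}\label{HJ}
\Phi\Phi_p-\tfrac14p\Phi_p^2+p\Phi_u=3p ,
\end{equation}
and obtain
\begin{equation}\label{bulk}
\dv W+pK_L=\frac{|\nabla_Lp|^2}{p}+\frac p2|A^\circ|^2+\frac{3p}4(H_L-\Phi_p)^2+\frac p2(R+6)\geq0 .
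\end{equation}

The solution $\Phi=2p$ of (\ref{HJ}) leads to $\Delta u=3|\nabla u|$. We use a different one,
\begin{equation}\label{phi}
\Phi=u\,\phi(p/u),\qquad
\phi(s)=\begin{cases}2s,&0\leq s\leq1,\\ 3-\frac14(3-s^2)^2,&1\leq s\leq\sqrt3,\\ 3,&s\geq\sqrt3.\end{cases}
\end{equation}
Equation (\ref{HJ}) is immediate on the first and last interval. On the middle one put $y=3-s^2$, so that $\Phi_p=sy$ and $\Phi_u=3-\frac14y^2-s^2y$. The left hand side of (\ref{HJ}) divided by $p$ is then $3+(3-s^2)y-\frac14(y+s^2+1)y^2=3$.

The function $\phi$ is continuously differentiable, with $0\leq\phi'\leq2$ and $0\leq\phi\leq\min(2s,3)$. Setting $\Phi=F=0$ for $u\leq0$, both $\Phi$ and $F$ are Lipschitz and
\begin{equation}\label{Fbound}
0\leq\Phi\leq2p,\qquad0\leq F\leq3p .
\end{equation}
What we gain over $\Phi=2p$ is the difference $\omega(s)=2s-\phi(s)$. It is non-decreasing and vanishes for $s\leq1$. On the middle interval it equals $\frac14(s-1)^3(s+3)\geq(s-1)^3$, and after that it has slope $2$. Maximizing $\zeta(s-1)-(s-1)^3$ over $s\geq1$, we find
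\begin{equation}\label{legendre}
\zeta(s-1)-\omega(s)\leq2(\zeta/3)^{3/2}\qquad\mbox{for all } s\geq0,\quad0\leq\zeta\leq2 .
\end{equation}
This inequality will eliminate the unknown normal derivative of $u$ from the boundary term.

\section{The regulated inequality}

The term $pK_L$ in (\ref{bulk}) integrates to the Euler characteristics of the level surfaces, so we need to control their topology. In appendix \ref{appB} we cut $C_\epsilon$ along minimal spheres and projective planes and keep the piece $M$ that contains $\Sigma_\epsilon$. It satisfies (\ref{R6}) and (\ref{exp}), and its inner boundary has $H\geq0$. If $\widehat M$ is obtained by filling each inner boundary sphere with a ball, then
\begin{equation}\label{top}
\mbox{every embedded sphere in $\widehat M$ is null-homotopic.}
\end{equation}

Let $f\geq0$ be a non-zero function on $\Sigma_\epsilon$ with H\"older continuous second derivatives. We solve (\ref{eq}) on $M$ with the boundary conditions
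\begin{equation}\label{bc}
\begin{array}{ll}
u=f&\mbox{on }\Sigma_\epsilon,\\
u_n\equiv\partial_nu=0&\mbox{on inner spheres},\\
u=0&\mbox{on the other inner components}.
\end{array}
\end{equation}
To see that a solution exists, multiply $F$ and $f$ by a parameter in $[0,1]$. By (\ref{Fbound}), any solution of the resulting problem satisfies a linear equation $\Delta u=B\cdot\nabla u$ with $|B|\leq3$. The maximum principle gives $0\leq u\leq\max f$, and the linear estimates then bound $u$ in $W^{2,r}$ for every finite $r$, uniformly in the parameter. The Leray--Schauder theorem \cite{GT} provides a solution. Since $F$ is Lipschitz, $u$ is $C^2$ up to the boundary and belongs to $W^{3,r}$ locally. It is positive in the interior by the strong maximum principle.

Almost every $c$ is a regular value of both $u$ and $u|_{\partial M}$, because Sard's theorem holds for $C^2$ functions in two dimensions and for $W^{3,r}$ functions with $r>3$ in three \cite{Figalli}. Fix such a $c>0$, and let $L$ be a component of $L_c$ that does not meet $\Sigma_\epsilon$. Its boundary circles lie on inner spheres. Capping them with disjoint discs in the balls, we get a closed orientable surface $\widehat L\subset\widehat M$. If $\widehat L$ were a sphere, by (\ref{top}) it would bound a compact region $U$ in the interior of $\widehat M$. On the boundary of $U\cap M$ we would have either $u=c$ or $u_n=0$. The maximum principle and the Hopf lemma would give $u\equiv c$ there, which is impossible at a regular value. Therefore
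\begin{equation}\label{chi}
\chi(L)\leq\chi(\widehat L)\leq0\qquad\mbox{if }L\cap\Sigma_\epsilon=\emptyset .
\end{equation}

We now integrate (\ref{bulk}) over $M$ and apply the Gauss--Bonnet theorem to each level surface. This is done in appendix \ref{appC}, where the critical points of $u$ are also treated. The inner boundary contributes with the favourable sign, and the result is
\begin{equation}\label{reg}
\int_{\Sigma_\epsilon}\left(\Phi\,\frac{u_n}{p}-Hp+\nabla f\cdot\nabla\vartheta\right)dA_\gamma+2\pi\int_0^{\max f}\chi(L_c)\,dc\ \geq\ 0 .
\end{equation}
Here $\sinh\vartheta=u_n/|\nabla f|$. The term with $\vartheta$ is omitted where $\nabla f=0$, and the integrand is zero where $p=0$. A boundary term of the same form appears in the quasi-local mass of \cite{AKY}.

\section{Removing the regulator}

In this section we prove the inequality
\begin{equation}\label{master}
\kappa^2Q[N]\ \geq\ -2\int_{N>0}N\left(\frac{\cK[N]}{3}\right)^{3/2}dA_h
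\end{equation}
in the following two situations.
\begin{enumerate}
\item[(a)] $N$ is smooth and positive on $\Sigma$ with $\cK[N]\geq0$, the genus of $\Sigma$ is at least two, and $C_\epsilon$ retracts onto $\Sigma_\epsilon$.
\item[(b)] $N$ vanishes outside a smooth closed disc $D\subset\Sigma$, and $\cK[N]>0$ in its interior. On $D$ we have $N=\beta^m$ with $m>2$, where $\beta$ is smooth, positive inside $D$, and has a simple zero on $\partial D$.
\end{enumerate}
A retraction is a continuous map $C_\epsilon\to\Sigma_\epsilon$ that is the identity on $\Sigma_\epsilon$. One exists, for example, for the connected sum of $\Sigma\times[0,1]$ with any compact three-manifold. In case (b) nothing is assumed about topology.

\subsection{Sections of higher genus}

Suppose first that $\cK[N]>0$. Both sides of (\ref{master}) are Weyl invariant, so we may take $N=1$ and $K<0$. We choose $f=1$, which gives $u_n=p$ on $\Sigma_\epsilon$.

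The retraction induces a map $M\to\Sigma_\epsilon$, and this extends to $\widehat M$ because $\pi_2(\Sigma)=0$. For a regular value $0<c<1$, the region $u\geq c$ shows that the union of the surfaces $\widehat L$ is homologous to $\Sigma_\epsilon$ in $\widehat M$. One of them therefore maps to $\Sigma_\epsilon$ with non-zero degree. Such a map is injective on real cohomology, so this component has at least the genus of $\Sigma$. Together with (\ref{chi}) we get
\[
2\pi\chi(L_c)\leq2\pi\chi(\Sigma)=\int_{\Sigma_\epsilon}K_\gamma\,dA_\gamma .
\]
The integrand in (\ref{reg}) is $\phi(p)-Hp=\delta+\delta\,(p-1)-\omega(p)$. For small $\epsilon$ we have $0<\delta<2$, and (\ref{legendre}) yields
\begin{equation}
\int_{\Sigma_\epsilon}\left(\delta+K_\gamma+2(\delta/3)^{3/2}\right)dA_\gamma\geq0 .
\end{equation}
By (\ref{exp}) the terms of order $\epsilon^2$ cancel, and the integrand is $\epsilon^3\left(\mu+2(|K|/3)^{3/2}\right)+o(\epsilon^3)$. Dividing by $\epsilon$ and letting $\epsilon\to0$ gives (\ref{master}).

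If only $\cK[N]\geq0$, choose $N_0$ such that $N_0^{-2}h$ is hyperbolic. Since $\cK$ is affine in $\ln N$, we have $\cK[N^{1-\eta}N_0^\eta]>0$ for $0<\eta<1$, and we let $\eta\to0$.

\subsection{Lapse supported in a disc}

By a Weyl transformation we arrange that $K=0$ on $D$. Then $\ln N$ is strictly superharmonic, and on $D$
\begin{equation}\label{flat}
\delta=\epsilon^3\mu+o(\epsilon^3),\qquad K_\gamma=O(\epsilon^4).
\end{equation}
There are no interior critical points of $N$ near $\partial D$. After an arbitrarily small smooth perturbation supported inside $D$, which changes both sides of (\ref{master}) arbitrarily little, we may assume that the interior critical points are non-degenerate and finite in number. We choose $f=N$ and write $a=|\nabla f|$ and $e=\nabla f/a$. Derivatives in this subsection refer to $\gamma$ unless indicated otherwise.

Outside $D$ we have $u=0$, so the integrand of (\ref{reg}) is $-Hp\leq0$ and may be dropped. Inside $D$ the function $f$ has no local minimum. For regular $c>0$ the set $\{f\geq c\}$ is therefore a union of discs. A component of $L_c$ that meets $\Sigma_\epsilon$ contains the boundary of at least one of these discs, and it has $\chi\leq1$. With (\ref{chi}) this gives
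\begin{equation}
\chi(L_c)\leq\chi(\{f\geq c\}).
\end{equation}
The boundary of $\{f\geq c\}$ has geodesic curvature $-\dv e$. Using the Gauss--Bonnet theorem, the coarea formula and $\int\dv(ae)=\int\Delta f=0$, we obtain
\begin{equation}\label{GB}
2\pi\int\chi(L_c)\,dc\leq\int_D(fK_\gamma-a\dv e)\,dA_\gamma=\int_D(fK_\gamma+\nabla f\cdot\nabla\ln a)\,dA_\gamma .
\end{equation}

Since $p^2=a^2+u_n^2$, we have $\vartheta+\ln a=\ln(p+u_n)$. This suggests the variables
\begin{equation}
w=\frac{p+u_n}{2f},\qquad\alpha=|\nabla\ln f|^2,\qquad q=-\Delta\ln f ,
\end{equation}
in terms of which
\begin{equation}\label{sv}
s\equiv\frac pf=w+\frac{\alpha}{4w},\qquad v\equiv\frac{u_n}{p}=1-\frac{\alpha}{2ws}.
\end{equation}
The gradient terms in (\ref{reg}) and (\ref{GB}) add up to $\alpha f+\nabla f\cdot\nabla\ln w$. We integrate the second term by parts, using $\Delta f=(\alpha-q)f$. At fixed $\epsilon$ the function $p$ is bounded and $a^2/2p\leq p+u_n\leq2p$, so $|\ln w|$ is at most a constant times $1+|\ln a|+|\ln f|$. Hence neither $\partial D$ nor the critical points of $f$ contribute. We arrive at
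\begin{equation}\label{local}
\int_DN\,(b+K_\gamma)\,dA_\gamma\geq0,\qquad
b=v\,\phi(s)-(2-\delta)s+\alpha+(q-\alpha)\ln w .
\end{equation}

The solution $u$ enters $b$ only through the positive number $w$, and $b$ can be bounded independently of it. In appendix \ref{appD} we show that, whenever $|\delta|\leq\min(q,1)$,
\begin{align}
b&\leq3+2\alpha+2q^{3/2},\label{crude}\\
b&\leq\delta+4\alpha|\delta|+\frac{2}{\sqrt{1-\alpha/2}}\left(\frac{q+\delta}{3}\right)^{3/2}
\qquad\mbox{if }\alpha\leq\tfrac1{64},\ q\leq\tfrac12 .\label{fine}
\end{align}

The function $\beta^2\cK[N]=m(|\nabla\beta|_h^2-\beta\Delta_h\beta)$ is positive on the closed disc, and it stays uniformly positive when $h$ is replaced by $\epsilon^2\gamma$. So there are positive constants $c_i$, independent of $\epsilon$, with
\[
q\geq c_1\,\epsilon^2/\beta^2,\qquad\alpha+q\leq c_2\,\epsilon^2/\beta^2 .
\]
By (\ref{flat}), the condition $|\delta|\leq\min(q,1)$ then holds throughout $D$ for small $\epsilon$. Where (\ref{fine}) applies it gives $b\leq c_3\,\epsilon^3/\beta^3$. Elsewhere $\epsilon/\beta$ is bounded away from zero, and (\ref{crude}) gives a bound of the same form. Thus $\epsilon^{-3}Nb\leq c_4\,\beta^{m-3}$, which is integrable because $m>2$. At almost every point of $D$, (\ref{fine}) gives
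\[
\limsup_{\epsilon\to0}\,\epsilon^{-3}b\leq\mu+2\left(\cK[N]/3\right)^{3/2}.
\]
We divide (\ref{local}) by $\epsilon$ and apply Fatou's lemma. This proves (\ref{master}) in case (b).

\section{Lower bounds on the holographic energy}

The simplest lapse of type (b) lives on a flat disc of radius $\ell$. It is $N=(1-|x|^2/\ell^2)^3$, for which $\cK=12\ell^{-2}(1-|x|^2/\ell^2)^{-2}$. The integrand in (\ref{master}) is then constant, and we find
\begin{equation}\label{QEI}
\int_{|x|<\ell}\left(1-\frac{|x|^2}{\ell^2}\right)^3T_{00}\,d^2x\ \geq\ -\frac{2}{G\ell}.
\end{equation}

To bound the total energy we write the constant lapse as a superposition of such functions. Let $d$ be the distance function of $h$, let $\ell$ be smaller than the injectivity radius, and define
\begin{equation}\label{part}
N_y(x)=\frac{1}{Z(x)}\left(1-\frac{d(x,y)^2}{\ell^2}\right)_+^3,\qquad
Z(x)=\int_\Sigma\left(1-\frac{d(x,y)^2}{\ell^2}\right)_+^3dA_h(y),
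\end{equation}
where the subscript $+$ denotes the positive part. By construction $\int N_y\,dA_h(y)=1$, so
\begin{equation}
Q[1]=\int_\Sigma Q[N_y]\,dA_h(y).
\end{equation}
Put $\eta=\ell^2\max|K|$. In appendix \ref{appE} we show that for small $\eta$ each $N_y$ is of type (b), and that (\ref{master}) gives
\begin{equation}\label{each}
\kappa^2Q[N_y]\geq-\frac{64+O(\eta)}{\ell^3},
\end{equation}
with a universal constant in the error term.

We can now state the main result. {\it There is a universal constant $\eta_0>0$ with the following property. Let $h$ be any metric on a closed surface $\Sigma$, and let $\ell$ be smaller than its injectivity radius and satisfy $\ell^2\max|K|\leq\eta_0$. Then every AlAdS$_4$ spacetime with boundary metric $-dt^2+h$ that contains a hypersurface obeying (i)--(iii) has}
\begin{equation}\label{main}
E_h\ \geq\ -\frac{65}{8\pi G}\,\frac{{\rm Area}(\Sigma,h)}{\ell^3}.
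\end{equation}
{\it If in addition $\Sigma$ has genus at least two, $K\leq0$, and $C_\epsilon$ retracts onto $\Sigma_\epsilon$, then}
\begin{equation}\label{sharp}
E_h\ \geq\ -\frac{1}{12\sqrt3\,\pi G}\int_\Sigma|K|^{3/2}\,dA_h ,
\end{equation}
{\it and the constant in this inequality is optimal.}

The second bound is case (a) of (\ref{master}), and its optimality is shown in section \ref{hyp}. Staticity was needed only to identify $Q[1]$ with a conserved energy. On an umbilic section of any boundary, and for any smooth $N>0$, the same bounds hold for $Q[N]$ with $h$ replaced by $N^{-2}h$.

\section{Examples}

\subsection{Spherical sections}

Let $\Sigma$ be a sphere with $h=e^{2\sigma}h_0$, where $h_0$ is the unit round metric. The complement of any point is conformal to the plane, so (\ref{QEI}) holds for all $\ell$. As $\ell\to\infty$ the right hand side tends to zero. The lapse, expressed in the frame $h_0$, increases to $1+\cos\theta$, where $\theta$ is measured from the antipode of the removed point. Thus $Q[1+\cos\theta]\geq0$ for every axis. Adding the inequalities for opposite axes shows that $Q[1]\geq0$ in the frame $h_0$. For $\sigma=0$ this is the usual positive energy theorem, and for general $\sigma$ it is the positivity of the weighted energy of \cite{CW}. Under our assumptions both are limits of (\ref{QEI}).

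In the same frame the conserved energy is $E_h=Q[e^{-\sigma}]$, which can be negative \cite{HW}. It is bounded by (\ref{main}), and near the round metric we can say more. Fix $\lambda_0>0$ so that $\|N-1\|_{C^2}\leq\lambda_0$ forces the curvature of $N^{-2}h_0$ to lie in $[\frac12,2]$. The injectivity radius is then at least $\pi/\sqrt2$, so (\ref{main}) bounds $Q[N]$ uniformly for such $N$. If $\lambda=\|e^{-\sigma}-1\|_{C^2}/\lambda_0\leq1$, we can write $e^{-\sigma}=(1-\lambda)+\lambda N$ with $N$ in this class. Hence
\begin{equation}
E_h\geq\lambda\,Q[N]\geq-\frac{\rm const}{G}\,\|e^{-\sigma}-1\|_{C^2}.
\end{equation}
The lower bound therefore tends to zero as the boundary becomes round, with no smallness assumption on the bulk.

\subsection{Hyperbolic black holes}\label{hyp}

Let $h$ have $K=-1$ on a surface of genus $\mathfrak g\geq2$. The metrics
\begin{equation}
ds^2=-Vdt^2+\frac{d\rho^2}{V}+\rho^2h,\qquad V=\rho^2-1-\frac\mu\rho ,
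\end{equation}
are vacuum solutions with constant energy density $\mu/\kappa^2$. For $\mu>-2/(3\sqrt3)$ the largest zero of $V$ is positive and simple. The static slice outside it is a product with a minimal inner boundary, so all assumptions of (\ref{sharp}) hold. Since the area of $\Sigma$ is $4\pi(\mathfrak g-1)$, that bound reads
\begin{equation}\label{ext}
E_h\geq-\frac{\mathfrak g-1}{3\sqrt3\,G}.
\end{equation}
The black hole energies approach this value as $\mu\to-2/(3\sqrt3)$, so the constant in (\ref{sharp}) cannot be improved. In the normalization of \cite{LN}, (\ref{ext}) says that the mass is at least $-1/(3\sqrt3)$. This is the bound obtained there for the supremum of the mass aspect.

The extremal solution also explains the choice (\ref{phi}). Its horizon is at $\rho_0=1/\sqrt3$ and $V=(\rho-\rho_0)^2(1+2\rho_0/\rho)$. For $u=\rho-\rho_0$ we have $p=\sqrt V$, and $s=p/u$ satisfies $s^2=1+2\rho_0/\rho$. Thus $s$ runs from $1$ at infinity to $\sqrt3$ at the horizon, and
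\[
H_L=\frac{2p}{\rho}=s(3-s^2)=\phi'(s).
\]
This $u$ solves (\ref{eq}), and every term on the right hand side of (\ref{bulk}) vanishes.

\subsection{The AdS soliton}

Consider a rectangular flat torus whose shorter side has length $L$. Filling that circle gives the AdS soliton \cite{HM}, with $\mu=-32\pi^3/(27L^3)$. As explained in \cite{CS}, the spinorial argument fails for such solutions because of the spin structure. The bound (\ref{main}) does apply. Here $\eta=0$ and we may let $\ell\to L/2$, so by (\ref{each}) the average of $\mu$ is at least $-512/L^3$.

The soliton shows that the dependence of (\ref{main}) on the area and on $\ell$ is the correct one. The numerical constant is not optimal, and for flat tori the sharp value is that of \cite{BH}. The soliton also violates (\ref{master}) with $N=1$, for which $\cK=0$. Some topological assumption is therefore needed once the support of $N$ is not contained in a disc.

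\section{Conclusions}

It was suggested in \cite{CS} that an energy bound might serve to select admissible boundary metrics. For static boundaries in four dimensions, and spacetimes with a maximal slice, we have found that boundedness from below excludes none of them. The spinorial conditions guarantee that the lower bound is zero. When they fail the energy may be negative, but only by an amount of Casimir type, fixed by the geometry of the boundary.

The underlying statement is the local inequality (\ref{master}). It is an analogue, for classical holographic states in $2+1$ dimensions, of the quantum energy inequalities of two dimensional conformal field theory \cite{Flanagan,FH}. For a free field in $3+1$ dimensions no such spatially averaged inequality exists \cite{FHR}, so we do not expect the localization argument to carry over directly to AdS$_5$.

Three questions remain open. The first is whether the maximal slice can be dispensed with under the dominant energy condition. The second is whether stationary boundaries obey a similar bound. The third is the exact infimum of $E_h$ for a general $h$. Now that it is known to be finite, one may ask whether it is attained by a static solution.

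\appendix

\section{The regulating surface}\label{appA}

The value and the normal derivative of a Weyl factor along $\Sigma$ can be chosen independently. We use the first to fix $h$. Since $\Sigma$ is umbilic, we can use the second to make it totally geodesic, so that $g_{(0)}=-dt^2+h+O(t^2)$.

Let $\bar n$ and $\bar k$ be the unit normal and extrinsic curvature of $C$ in the metric $dz^2+g$. The physical mean curvature of $C$ is $z\tr\bar k-3\bar n(z)$. Its vanishing at $z=0$ gives $\tau_1=0$. Then $\tr\bar k=2\tau_2+O(z)$ and $\bar n(z)=2\tau_2z+O(z^2)$, so the next order gives $\tau_2=0$. Thus $C$ is a graph $t=O(z^3)$, which proves the first formula in (\ref{exp}).

The normal plane of $\Sigma_\epsilon$ in spacetime is spanned by $-z\partial_z$ and a unit timelike vector tangent to $z=\epsilon$. The expansion along the latter is $O(\epsilon^3)$. The normal $n$ of $\Sigma_\epsilon$ within $C$ differs from $-z\partial_z$ by a boost of rapidity $O(\epsilon^2)$. Hence, up to $O(\epsilon^4)$, $H$ is the expansion along $-z\partial_z$, and
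\begin{equation}
H=2-\epsilon^2\tr_hg_{(2)}-\tfrac32\epsilon^3\tr_hg_{(3)}+o(\epsilon^3).
\end{equation}
In three dimensions the trace of the Schouten tensor over a plane is the sectional curvature of that plane. By the Gauss equation, $-\tr_hg_{(2)}=K$. Finally, $g_{(3)}$ is traceless, so $\frac32\tr_hg_{(3)}=\frac32g_{(3)}(e_0,e_0)=\mu$.

\section{Cutting along minimal spheres}\label{appB}

We use the following theorem of Meeks and Yau \cite[Theorem 7]{MY}. In a compact Riemannian three-manifold with convex boundary, $\pi_2$ is generated as a $\pi_1$-module by finitely many minimal spheres with disjoint images, each of which is embedded or doubly covers an embedded projective plane.

We first make the inner boundary of $C_\epsilon$ strictly mean convex. Multiply the metric by $e^{\eta\psi}$, where $\psi$ is supported near the inner boundary and $\partial_n\psi>0$ there. A further constant factor $1+O(\eta)$ restores $R\geq-6$. If $\eta>0$ is small enough, depending on $\epsilon$, the expansions (\ref{exp}) are unaffected.

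Next we attach to every boundary component a short collar with metric $dr^2+\gamma_r$, whose leaves are strictly mean convex. Multiplying $\gamma_r$ by a non-decreasing function of $r$, equal to one near $r=0$ and steep at the far end, makes the last leaf convex. The theorem applies to the extended manifold. By the maximum principle the minimal surfaces avoid the collars and lie in the interior of $C_\epsilon$. We discard the collars, cut along these surfaces, and let $M$ be the piece that contains $\Sigma_\epsilon$. A projective plane in an orientable manifold is one-sided, so all new boundary components are minimal spheres.

It remains to prove (\ref{top}). The inner spheres are contractible in $\widehat M$. The inclusion $M\to\widehat M$ is therefore homotopic to a map that sends all of them to one point $o$. Sending the rest of $C_\epsilon$ to $o$ as well, we obtain a continuous map $j:C_\epsilon\to\widehat M$. It collapses each of the generating spheres, so it is trivial on $\pi_2(C_\epsilon)$. Any sphere in $\widehat M$ can be pushed off the balls into $M$. It is then homotopic to its image under $j$, and hence null-homotopic.

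\section{Integration of the bulk identity}\label{appC}

Following \cite{Stern,BKKS} we regularize at the critical points. Let $p_\eta=(p^2+\eta)^{1/2}$, $Y=\nabla^2u(\nabla u,\cdot)$ and
\[
W_\eta=\frac{Y+(\Phi-\Delta u)\nabla u}{p_\eta}.
\]
This field is continuous up to the boundary and locally in $W^{1,r}$. Almost everywhere,
\begin{align*}
\dv W_\eta={}&\frac1{p_\eta}\left(|\nabla^2u|^2-\frac{|Y|^2}{p_\eta^2}\right)+\frac{(\Delta u-\Phi)\,Y\cdot\nabla u}{p_\eta^3}\\
&+\frac{{\rm Ric}(\nabla u,\nabla u)+(\Phi-\Delta u)\Delta u+\nabla\Phi\cdot\nabla u}{p_\eta}.
\end{align*}
The first term is non-negative. By (\ref{Fbound}) the others are bounded by a constant times $p+|\nabla^2u|$, uniformly in $\eta$, and they vanish where $p=0$. The boundary values of $W_\eta$ are also uniformly bounded. The divergence theorem and Fatou's lemma give
\[
\int_{\partial M\cap\{p>0\}}W\cdot n\ \geq\ \int_{\{p>0\}}\dv W .
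\]
We apply the coarea formula to the right hand side, and use (\ref{bulk}) and the Gauss--Bonnet theorem on the regular level surfaces. Write $f=u|_{\partial M}$ and $a=|\nabla f|$ on all of $\partial M$, and let $k_g$ be the geodesic curvature of $\partial L_c$ in $L_c$. Then
\begin{equation}\label{int}
\int_{\partial M\cap\{p>0\}}W\cdot n-\int_{\partial M\cap\{a>0\}}a\,k_g+2\pi\int\chi(L_c)\,dc\geq0 .
\end{equation}

Where $a>0$, let $e=\nabla f/a$, let $e'$ be the unit tangent of $\partial L_c$, and let $\Pi$ be the extrinsic curvature of $\partial M$. The outward conormal of $L_c$ is $(an-u_ne)/p$, so
\[
p\,k_g=a\,\Pi(e',e')-u_n\dv e .
\]
From $\nabla^2u(e,n)=e(u_n)-a\Pi(e,e)$ and $\Delta u=\nabla^2u(n,n)+Hu_n+\Delta f$ we get
\[
p\,W\cdot n=a\,e(u_n)-a^2\Pi(e,e)-u_n(Hu_n+\Delta f)+\Phi u_n .
\]
Since $\Delta f=e(a)+a\dv e$, these combine into
\begin{equation}\label{bdy}
W\cdot n-a\,k_g=\Phi\frac{u_n}p-Hp+\frac{a\,e(u_n)-u_n\,e(a)}{p}.
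\end{equation}
The last term is bounded. Substituting $u_n=a\sinh\vartheta$ and $p=a\cosh\vartheta$ shows that it equals $\nabla f\cdot\nabla\vartheta$. On the set $a=0$ we have $\Delta f=0$ almost everywhere, so there $W\cdot n$ is given by the first two terms of (\ref{bdy}).

On an inner sphere $u_n=0$, and on the other inner components $a=\Phi=0$. In both cases the integrand is $-Hp\leq0$. Dropping these contributions from (\ref{int}) gives (\ref{reg}).

\section{Estimates for the boundary integrand}\label{appD}

We prove (\ref{crude}) and (\ref{fine}) for all $w>0$, assuming $|\delta|\leq\min(q,1)$.

For (\ref{crude}) we use $v\phi\leq3$ and $2-\delta\geq1$ in (\ref{local}), which gives
\[
b\leq3+\alpha+(q\ln w-w)-\alpha\left(\ln w+\frac1{4w}\right).
\]
Now $q\ln w-w\leq3qw^{1/3}-w\leq2q^{3/2}$, and $\ln w+1/(4w)\geq1-\ln4>-1$. This proves (\ref{crude}).

For (\ref{fine}) we substitute $\phi=2s-\omega$ and (\ref{sv}), and obtain
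\[
b=\delta s+q\ln w-v\,\omega(s)-\alpha\left(\ln w-1+\frac1w\right).
\]
The last bracket is non-negative. Since $\ln w\leq w-1$,
\begin{equation}\label{bsplit}
b\leq\delta+\frac{\alpha|\delta|}{4w}+(q+\delta)(w-1)-v\,\omega(s)-\alpha\left(\ln w-1+\frac1w\right).
\end{equation}
We have $0\leq q+\delta\leq1$ and $\alpha\leq1/64$, and we distinguish three ranges.

\medskip\noindent
$\bullet\ w\geq1$. Here $s\geq w$ and $v\geq1-\alpha/2$, so $v\,\omega(s)\geq(1-\alpha/2)\,\omega(w)$. Applying (\ref{legendre}) with $\zeta=(q+\delta)/(1-\alpha/2)$ gives (\ref{fine}).

\medskip\noindent
$\bullet\ 1/16\leq w<1$. Here $sv=w-\alpha/(4w)\geq0$. The last three terms of (\ref{bsplit}) are non-positive, and $b\leq\delta+4\alpha|\delta|$.

\medskip\noindent
$\bullet\ w<1/16$. From $0\leq\omega\leq2s$ and $-sv\leq\alpha/(4w)$ we get $-v\,\omega\leq\alpha/(2w)$. Thus
\[
b\leq\delta+\alpha\left(1+\ln\frac1w-\frac1{4w}\right)\leq\delta ,
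\]
because the bracket is negative at $1/w=16$ and decreases with $1/w$ beyond that value.

\section{The partition of unity}\label{appE}

By a constant Weyl transformation we set $\ell=1$, so that $|K|\leq\eta$. We take $\eta\leq1$, and all error terms below have universal constants. Let $\xi$ be normal coordinates for $y$ centred at $x$. For $d=|\xi|\leq1$, the Jacobi equation gives
\[
dA_h(y)=(1+O(\eta))\,d^2\xi,\qquad\nabla_xd^2=-2\xi,\qquad\Delta_xd^2=4+O(\eta).
\]
The function $Z$ is smooth, being the integral of a smooth function over the unit ball of $T_x\Sigma$. The integrand in (\ref{part}) is $C^2$ in $x$, so we may differentiate it twice at fixed $y$. This gives
\begin{align*}
Z&=\int_{|\xi|<1}(1-|\xi|^2)^3\,d^2\xi+O(\eta)=\frac\pi4+O(\eta),\\
\nabla Z&=\int_{|\xi|<1}6(1-|\xi|^2)^2\,\xi\,d^2\xi+O(\eta)=O(\eta),\\
\Delta Z&=\int_{|\xi|<1}\left[24(1-|\xi|^2)|\xi|^2-12(1-|\xi|^2)^2\right]d^2\xi+O(\eta)=O(\eta).
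\end{align*}
For small $\eta$ it follows that $\Delta\ln Z=O(\eta)$, and
\begin{equation}
\cK[N_y]=\frac{3\Delta d^2}{1-d^2}+\frac{12d^2}{(1-d^2)^2}+\Delta\ln Z-K=\frac{12+O(\eta)}{(1-d^2)^2}.
\end{equation}
This is positive, so $N_y$ is of type (b) with $m=3$ and $\beta=(1-d^2)Z^{-1/3}$. The powers of $1-d^2$ cancel in
\[
2N_y\left(\cK[N_y]/3\right)^{3/2}=\frac{64}{\pi}+O(\eta).
\]
The support of $N_y$ has area $\pi+O(\eta)$, so (\ref{master}) gives $\kappa^2Q[N_y]\geq-64-O(\eta)$. Restoring $\ell$ we obtain (\ref{each}). We choose $\eta_0$ so small that these estimates hold and the error term is at most one.

\end{document}
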